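\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ba}{\mathbf a}
\newcommand{\pb}{\bar p}
\newcommand{\pt}{\tilde p}
\newcommand{\Zt}{\tilde Z}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\langle#1\rangle}

\title[Riemann problem for periodic waves]{The Riemann problem for periodic waves of parabolic systems with conservation laws}
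\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a parabolic system with conservation laws whose initial data join two nearby periodic traveling waves with different periods and different means. The waves are assumed to be diffusively spectrally stable, and their Whitham system to be strictly hyperbolic, genuinely nonlinear and nonresonant. We prove that the solution is global and converges, up to phase modulation and shifts, to the superposition of shocks and rarefaction waves that solves the Riemann problem for the Whitham system. The number of conservation laws, the order of the equation and the wave pattern are arbitrary. We also prove that every weak Lax shock of the Whitham system is realized by an exact solution which is time-periodic in a moving frame.
\end{abstract}

\maketitle

\textbf{\small AMS Subject Classification}: {\small 35B10, 35B35, 35B40, 35L65, 35K55}

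{\small Keywords: Periodic traveling wave, Whitham system, Riemann problem, viscous shock, rarefaction wave}

\section{Introduction}

This paper deals with the system
\begin{equation}\label{eq}
\p_t u+\p_x f(u,\p_xu,\dots,\p_x^{2d-1}u)=g(u,\p_xu,\dots,\p_x^{2d-1}u),\qquad x\in\R,\ t>0,
\end{equation}
where $u\in\R^n$, $d\ge1$, the functions $f,g$ are smooth, and the first $m\geq1$ components of $g$ vanish. Examples are viscous conservation laws, reaction-diffusion systems with a conserved quantity, and the Kuramoto--Sivashinsky (KS) equation $u_t+uu_x+u_{xx}+u_{xxxx}=0$, with or without a dispersive term.

A stable periodic traveling wave of \eqref{eq} lies in a family with $N:=m+1$ parameters. Slow modulations of these parameters are formally governed by a system of $N$ conservation laws, the Whitham system \cite{FST,Serre,NR}. Its Riemann problem corresponds to data for \eqref{eq} that look like one wave train on the left and like another on the right.

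Stability under localized perturbations was proved in \cite{JZ,BJNRZ}. Johnson, Noble, Rodrigues and Zumbrun \cite{JNRZ} allowed different phases at $\pm\infty$ and identified the large time behavior, but the period and the means must be the same at both ends. They also asked for a counterpart, in the presence of conservation laws, of the modulation theory of Doelman, Sandstede, Scheel and Schneider \cite{DSSS}. Validity of the Whitham system on long finite time intervals was obtained in \cite{HRS} for a Ginzburg--Landau model with a conservation law. For reaction-diffusion systems the Whitham equation is scalar. There, weak shocks were constructed in \cite{DSSS} and phase offsets were treated in \cite{SSSU,IS,AdR}, while general data with different wave numbers at $\pm\infty$ are listed as an open problem in \cite{AdR}. For composite waves with constant end states we refer to \cite{KVW,KMV}, and for shocks of scalar equations with periodic flux to \cite{DK}. The purpose of this paper is to solve the Riemann problem for nearby wave trains of \eqref{eq}.

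\medskip

We now state the hypotheses. Let $\bar U$ be a smooth nonconstant periodic traveling wave. After rescaling $x$ and passing to a moving frame, $\bar U$ is stationary and has period $1$. Let $L$ be the linearization at $\bar U$, and let $L_\xi=e^{-i\xi x}Le^{i\xi x}$ act on $L^2(\T)$, $\T=\R/\mathbb Z$. We make the usual assumptions of parabolicity and diffusive spectral stability, cf.\ \cite{JNRZ}.
\begin{itemize}
\item[(H1)] Along $\bar U$, the eigenvalues of $(-1)^d\,\p f/\p(\p_x^{2d-1}u)$ have positive real parts.
\item[(H2)] For some $c_0>0$, the spectrum of $L_\xi$ lies in $\{\operatorname{Re}\mu\le-c_0\xi^2\}$ for $|\xi|\le\pi$. The only eigenvalue of $L_0$ on the imaginary axis is $0$, and its algebraic multiplicity is $N$.
\end{itemize}
By Lemma \ref{Lem-family} below, the nearby periodic waves are the translates of a smooth family $U_p(x-c(p)t)$. The parameter $p\in\R^N$ consists of the period $\Lambda(p)$ and the integrals of the first $m$ components over one period, and $\bar U=U_{\pb}$. The first $m$ components of $f-c(p)u$ are constant along the wave. Let $F(p)\in\R^N$ consist of $-c(p)$ and these constants. With the phase $y$ as space variable, the Whitham system is
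\begin{equation}\label{whitham}
\p_tp+\p_yF(p)=0 .
\end{equation}
\begin{itemize}
\item[(H3)] The eigenvalues $\lambda_1<\dots<\lambda_N$ of $DF(\pb)$ are real, distinct and nonzero, and all fields are genuinely nonlinear at $\pb$.
\end{itemize}
The group velocities in the variable $x$ are $c+\Lambda\lambda_k$, so $\lambda_k\neq0$ means that they differ from the phase velocity. The same nonresonance condition appears in \cite{DSSS}. We normalize the left and right eigenvectors of $DF(p)$ by $\nabla\lambda_k\cdot r_k=1$ and $l_jr_k=\delta_{jk}$.

By Lax's theorem \cite{Lax}, for $p_\pm$ near $\pb$ the Riemann problem for \eqref{whitham} has a solution $p^R(y/t)$ with constant states $p_-=p_0,p_1,\dots,p_N=p_+$. The states $p_{k-1}$ and $p_k$ are joined either by a Lax $k$-shock of speed $\sigma_k$ or by a $k$-rarefaction wave $p^R_k(y/t)$, possibly trivial. The strength $\delta_k=|\lambda_k(p_k)-\lambda_k(p_{k-1})|$ is $O(|p_+-p_-|)$. Let $\mathcal S$ be the set of indices of the shocks.

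To compare $u$ with $p^R$, we write $x=X(y,t)$ and use the unknown
\[
Z=(\ell,\ell\mathsf u)\in\R^{1+n},\qquad \ell=\p_yX,\qquad \mathsf u(y,t)=u(X(y,t),t).
\]
We let $X$ evolve by
\begin{equation}\label{gauge}
\p_tX=\mathsf c[Z]:=(-1)^{d+1}\p_y^{2d-1}\ell-\bar U'(y)\cdot\big(\mathsf u-\bar U(y)\big).
\end{equation}
With $\p_x=\ell^{-1}\p_y$ inside $f$ and $g$, the chain rule gives the closed system
\begin{equation}\label{eqZ}
\p_t\ell=\p_y\mathsf c,\qquad \p_t(\ell\mathsf u)+\p_y(f-\mathsf c\,\mathsf u)=\ell g .
\end{equation}
Conversely, a solution of \eqref{eqZ} with $\inf\ell>0$ determines $X$ up to a constant, and hence a solution of \eqref{eq}. Each wave train $U_p$ corresponds to a $1$-periodic steady state $Z_p(y)$ of \eqref{eqZ}. Set
\[
Z^R=Z_{p_0}+\sum_{k=1}^N\big(Z^R_k-Z_{p_{k-1}}\big),\qquad
Z_k^R(y,t)=\begin{cases}S_k(y-\sigma_kt-y_k(t),y),&k\in\mathcal S,\\ Z_{p^R_k(y/t)}(y),&k\notin\mathcal S,\end{cases}
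\]
where $S_k$ is the shock profile of Theorem \ref{Thm-shock} below and $y_k(t)$ is a shift.

\begin{Thm}\label{Thm}
Assume \textup{(H1)--(H3)} and let $s\ge2d+1$ be an integer. There are $\e_0,C>0$ with the following property. Let $u_0$ be such that, for some increasing diffeomorphism $X_0$ of $\R$ and some $p_\pm$, the function $Z_0=(X_0',X_0'\,u_0\circ X_0)$ belongs to $H^s_{loc}(\R)$ and
\begin{equation}\label{data}
\e:=|p_--\pb|+|p_+-\pb|+\norm{Z_0-Z_{p_-}}_{H^s(\R_-)}+\norm{Z_0-Z_{p_+}}_{H^s(\R_+)}\le\e_0 .
\end{equation}
Then \eqref{eq} has a global classical solution with $u(\cdot,0)=u_0$. There are diffeomorphisms $X(\cdot,t)$ with $X(\cdot,0)=X_0$, and $C^1$ shifts $y_k$, such that $\sup_t\norm{Z(t)-Z_{\pb}}_{L^\infty}\le C\e^{1/12}$ and
\begin{equation}\label{conv}
\lim_{t\to\infty}\Big(\norm{Z(t)-Z^R(t)}_{L^\infty(\R)}+\sum_{k\in\mathcal S}|\dot y_k(t)|\Big)=0 .
\end{equation}
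Moreover, $t^{-1}X(ty,t)$ converges locally uniformly to the continuous function that equals $y\Lambda(p^R(y))+c(p^R(y))$ away from the shocks.
\end{Thm}

\begin{Rem}
Condition \eqref{data} holds if $u_0\in H^s_{loc}$, $p_\pm$ are near $\pb$, and $u_0-U_{p_\pm}$ is small in $H^s(\R_\pm)$. To see this, glue the phase variables of the two wave trains on $[-1,1]$. Arbitrary phase offsets are allowed if they are introduced slowly. No integrability or zero mass condition is imposed, and the strengths $\delta_k$ need not be comparable.
\end{Rem}

\begin{Rem}
For KS waves, (H2) has been checked numerically on a band of periods \cite{FST,BJNRZ}. For odd steady KS waves, Galilean invariance gives the speeds $\pm(-V'/\Lambda)^{1/2}$, where $V(\Lambda)$ is the mean of $U^2/2$ over the odd wave of period $\Lambda$. Thus (H3) reads $V'<0$ and $(V'/\Lambda)'\ne0$. We do not verify these conditions here.

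An explicit example is the wave $A=\sqrt{1-k^2}\,e^{ikx-i\beta(1-k^2)t}$, $v=\bar v$, of the system
\[
A_t=A_{xx}+A-(1+i\beta)|A|^2A,\qquad v_t+vv_x=v_{xx},
\]
with $\beta\ne0$, $k>0$ small and $\bar v\notin\{-2\beta k,\ \beta(1-k^2)/k\}$. By the arguments of Section \ref{Sec-pre}, the hypotheses persist under small couplings that keep the conservation law.
\end{Rem}

\begin{Rem}
Theorem \ref{Thm} does not cover large jumps, linearly degenerate fields, or partially parabolic models such as the viscous Saint-Venant system. It gives no rate of convergence.
\end{Rem}

Let us describe the proof. The choice \eqref{gauge}, in the spirit of DeTurck's trick \cite{DeT}, turns the problem into a parabolic system with periodic coefficients. The period becomes a conserved density, and the Jordan block that $L_0$ generally has at $0$ disappears. As in the work of Xin, Yuan and Yuan \cite{XYY} and Huang and Yuan \cite{HY} on periodic perturbations, we subtract an ansatz that carries the oscillations at both infinities, and as in \cite{HY} we split functions on $\R\times\T$ into their mean over $\T$ and an oscillating part. Here the oscillations persist for all time, so the ansatz needs a corrector for each rarefaction wave and an exact profile for each shock.

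An averaging inequality then shows that the critical Bloch modes of the perturbation solve a viscous version of \eqref{whitham}, up to errors which are small compared with the dissipation. No entropy is assumed for \eqref{whitham}. We combine the shifts and the Poincar\'e inequality of Kang and Vasseur \cite{KV,KVW} with one interaction functional of Glimm--Bony type \cite{Glimm,Bony}, which also contains Goodman's weights \cite{Goodman}.

The exact profiles are provided by the second result.

\begin{Thm}[Shock profiles]\label{Thm-shock}
Assume \textup{(H1)--(H3)} and fix an integer $M\ge2d+1$. Let $p_l,p_r$ be sufficiently close to $\pb$ and joined by a Lax $k$-shock of \eqref{whitham} with speed $\sigma$ and strength $\delta>0$. Let $b=b_k(p_l)>0$ be the effective viscosity of Lemma \ref{Lem-crit}, and set
\[
\chi(\zeta)=\big(1+e^{-\delta\zeta/2b}\big)^{-1},\qquad p^\circ(\zeta)=p_l+\chi(\zeta)(p_r-p_l).
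\]
Then there is $S\in C^M(\R\times\T)$ such that $S(y-\sigma t-a,y)$ solves \eqref{eqZ} for every $a\in\R$, and
\begin{equation}\label{S-est}
\big|\p_\zeta^i\p_y^j\big(S(\zeta,y)-Z_{p^\circ(\zeta)}(y)\big)\big|\le C\delta^{3/2}e^{-\delta|\zeta|/4b},\qquad i+j\le M,
\end{equation}
with $C$ independent of $p_l,p_r$.
\end{Thm}

This solution is invariant under $(y,t)\mapsto(y+1,t+1/\sigma)$. So the corresponding solution of \eqref{eq} is time-periodic in a moving frame, and it connects translates of $U_{p_l}$ and $U_{p_r}$.

Section \ref{Sec-pre} contains the spectral preliminaries and the ansatz. Theorem \ref{Thm-shock} is proved in Section \ref{Sec-shock}, and the averaging inequality in Section \ref{Sec-av}. Section \ref{Sec-apriori} gives the a priori estimates and the proof of Theorem \ref{Thm}.

\section{Preliminaries and ansatz}\label{Sec-pre}

Throughout, $\norm{\cdot}$ is the $L^2$ norm, $\av{\cdot}$ is the mean over $y\in\T$, and $P:\R^{1+n}\to\R^N$ takes the first $N$ components. The letter $c_0$ denotes small positive constants. Write \eqref{eqZ} as
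\[
\p_tZ=\cN[Z]=\cD H(y,JZ),\qquad JZ=(Z,\dots,\p_y^{2d-1}Z).
\]
Here $H=(\mathsf F,\mathsf G)$ is smooth and $1$-periodic in $y$, $P\mathsf G=0$, and $\cD(h_1,h_2)=-\p_yh_1+h_2$. We abbreviate $H[Z]=H(y,JZ)$. The linearization at $Z_{\pb}=(1,\bar U)$ is $\cL=\cD H'J$, where $H'(y)$ is the derivative of $H(y,\cdot)$ at $JZ_{\pb}(y)$.

In the variables $(\ell,\mathsf u)$ the principal part of $\cL$ is block diagonal. It equals $-(-\p_y^2)^d$ times $\operatorname{diag}(1,(-1)^d\p f/\p(\p_x^{2d-1}u))$. By (H1), the Bloch operators $\cL_\xi$ are uniformly sectorial, and $\cL$ satisfies G\aa rding's inequality with a periodic symmetrizer.

\begin{Lem}\label{Lem-family}
The operators $\cL_\xi$ satisfy \textup{(H2)}, and $0$ is a semisimple eigenvalue of $\cL_0$. For $p$ near $\pb$ there is a unique periodic steady state $Z_p$ near $Z_{\pb}$ with $P\av{Z_p}=p$. It is smooth in $(y,p)$, and $P\mathsf F[Z_p]\equiv F(p)$. These steady states represent all periodic traveling waves near $\bar U$.
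\end{Lem}

\begin{proof}
The variation $X=y+\mathsf x$, $u=\bar U+\mathsf a$ produces the variation $\Theta(\mathsf x,\mathsf a)=(\p_y\mathsf x,\ \mathsf a+\p_y(\bar U\mathsf x))$ of $Z$. Linearizing \eqref{eq} and \eqref{gauge} gives
\[
\cL\,\Theta(\mathsf x,\mathsf a)=\Theta\big(K\mathsf x-\bar U'\cdot\mathsf a,\ L\mathsf a\big),\qquad K=-(-\p_y^2)^d-|\bar U'|^2 .
\]
The self-adjoint operators $K_\xi$ are uniformly negative because $\bar U'\not\equiv0$.

For $0<|\xi|\le\pi$, the map $\Theta_\xi$ is bijective on $C^\infty(\T)$. So the eigenvalues of $\cL_\xi$ are those of $L_\xi$ and $K_\xi$, with multiplicities. For $\xi=0$, the kernel of $\Theta_0$ is spanned by $(1,-\bar U')$, and its range consists of the functions whose first component has mean zero. The induced operators on this kernel and on the one-dimensional cokernel both vanish. Hence the algebraic multiplicities again agree, and (H2) holds for $\cL_\xi$.

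Since $P\av{\cL_0\,\cdot}=0$, the adjoint of $\cL_0$ has $N$ independent null vectors. So $0$ is semisimple, and the range of $\cL_0$ is $\{P\av\cdot=0\}$. The implicit function theorem applied to $Z\mapsto(\cN[Z],P\av Z)$ yields $Z_p$. For a steady state, $P\mathsf F$ is constant, and in particular so is $\mathsf c$. Thus $u$ is a traveling wave with speed $c(p)=\mathsf c$ and period $\av\ell$. We fix its phase by $X(0,0)=0$.

Conversely, let $U$ be a wave near $\bar U$ with period $\Lambda$ and speed $c$. As $K_0$ is invertible, the equation $\mathsf c=c$ has a solution $X=\Lambda y+\mathsf x(y)$ with $\mathsf x$ small and periodic. This gives a steady state near $Z_{\pb}$.
\end{proof}

Let $\cL_\xi(p)$ be the Bloch operators of the linearization at $Z_p$.

\begin{Lem}\label{Lem-crit}
There is $\xi_0\in(0,\pi)$ such that, for $p$ near $\pb$ and complex $|\xi|\le\xi_0$, the spectrum of $\cL_\xi(p)$ consists of a part in $\{\operatorname{Re}\mu\le-c_0\}$ and of $N$ eigenvalues
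\[
\mu_j(\xi)=-i\lambda_j(p)\xi-b_j(p)\xi^2+O(\xi^3),\qquad b_j(p)>0 .
\]
They have biorthogonal right and left eigenfunctions $\varphi_j(\xi),\psi_j(\xi)$ which are analytic in $\xi$, smooth in $(y,p)$, and satisfy $\varphi_j(0)=\p_pZ_p\,r_j$ and $\psi_j(0)=l_jP$.
\end{Lem}

\begin{proof}
The $N$ eigenvalues near $0$ have an invariant subspace that depends analytically on $\xi$. Take the basis $\Phi_\xi$ of it with $P\av{\Phi_\xi}=I$, so that $\Phi_0=\p_pZ_p$. In this basis $\cL_\xi(p)$ has the matrix $P\av{\cL_\xi(p)\Phi_\xi}$. Since $P\cN=-\p_yP\mathsf F$, this matrix equals $-i\xi(DF(p)+O(\xi))$. By (H3) it can be diagonalized analytically. The coefficients are real, so $\mu_j(-\xi)=\overline{\mu_j(\xi)}$ for real $\xi$, and the eigenfunctions can be chosen with the same symmetry. Hence $b_j$ is real. Finally, $b_j(\pb)>0$ by (H2).
\end{proof}

We now build the ansatz. All the states $p_k$ are within $O(\e)$ of $\pb$, and $\delta_k\lesssim\e$. In the rest of this section, $j$ ranges over $0\le j\le s$ unless stated otherwise.

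Let $k\notin\mathcal S$. Following \cite{MN}, let $\varpi$ solve $\varpi_t+\varpi\varpi_y=0$ with data $\frac12(\lambda_k(p_{k-1})+\lambda_k(p_k))+\frac{\delta_k}2\tanh y$. Let $p^k(y,t)$ be the point of the rarefaction curve with $\lambda_k(p^k)=\varpi$, and put $\nu_k=\p_y\varpi$. Let $y_0$ be the foot of the characteristic through $(y,t)$, and $\alpha_0=\frac{\delta_k}{2}\cosh^{-2}y_0$. Then
\[
\nu_k=\frac{\alpha_0}{1+t\alpha_0},\qquad \omega_k:=\frac{\alpha_0}{(1+t\alpha_0)^2}\le\nu_k .
\]
Since $\p_y=(1+t\alpha_0)^{-1}\p_{y_0}$, the function $\nu_k^2$ and all derivatives of $\nu_k$ of positive order are $O(\omega_k)$. Moreover $\nu_k\le\alpha_0^{1/8}(1+t)^{-7/8}$. So $\omega:=\sum_{k\notin\mathcal S}\omega_k$ satisfies
\begin{equation}\label{omega}
\norm{\omega(t)}_{L^1\cap L^\infty}\lesssim\e^{1/8}(1+t)^{-7/8}.
\end{equation}
We also recall that $p^k-p_k^R(y/t)\to0$ uniformly as $t\to\infty$.

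\begin{Lem}\label{Lem-rare}
There is a smooth function $Z^{(1)}_k(y;p)$, periodic in $y$, such that
\[
Z^k(y,t):=Z_{p^k}(y)+\nu_kZ^{(1)}_k(y;p^k)
\]
has a residual $E_k=\p_tZ^k-\cN[Z^k]$ with $|\p_y^jE_k|\lesssim\omega_k$.
\end{Lem}

\begin{proof}
We have $\p_yp^k=\nu_kr_k$ and $\p_tp^k=-\lambda_k\nu_kr_k$. By Taylor's formula, the residual of $Z_{p^k}(y)$ is $\nu_ka(y;p^k)+O(\omega_k)$, where $a(\cdot;p)$ is periodic. Likewise $P\mathsf F=F(p^k)+\nu_k\mathsf F_1(y;p^k)+O(\omega_k)$ with $\mathsf F_1$ periodic. Hence $P\av a=(DF-\lambda_k)r_k=0$, and we can solve $\cL_0(p)Z^{(1)}_k=a$. Adding $\nu_kZ_k^{(1)}$ changes the residual by $-\nu_ka+O(\omega_k)$. All these expansions can be differentiated.
\end{proof}

For $k\in\mathcal S$, take $S_k,\chi_k,p_k^\circ$ from Theorem \ref{Thm-shock} with $M=s+2d$, and set
\[
\zeta_k=y-\sigma_kt-y_k(t),\qquad p^k=p_k^\circ(\zeta_k),\qquad \nu_k=-\delta_k\chi_k'(\zeta_k),\qquad Z^k=S_k(\zeta_k,y).
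\]
Put $y_k=0$ for $k\notin\mathcal S$. The ansatz is
\begin{equation}\label{ansatz}
\pt=p_0+\sum_{k=1}^N(p^k-p_{k-1}),\qquad \Zt=Z_{p_0}+\sum_{k=1}^N(Z^k-Z_{p_{k-1}}).
\end{equation}
Let $\rho=\sum\rho_k$, where $\rho_k=\nu_k$ for a rarefaction wave and $\rho_k=\delta_k^{3/2}e^{-\delta_k|\zeta_k|/4b_k(p_{k-1})}$ for a shock. All derivatives of $\pt$ in $y$ are $O(\rho)$. Finally let
\[
\tau=\e\sum_k\delta_ke^{-c_0\delta_k(|y|+t)},\qquad \mathsf n(t)=\norm\tau^2+\norm\omega^2+\norm\omega_{L^1}^{4/3}.
\]
By \eqref{omega} and a direct integration,
\begin{equation}\label{n}
\int_0^\infty\mathsf n\,dt\lesssim\e^{1/6}.
\end{equation}

\begin{Lem}\label{Lem-ansatz}
If $y_k(0)=0$ and the $|\dot y_k|$ are small enough, then
\begin{equation}\label{eq-ansatz}
\p_t\Zt=\cD\big(H[\Zt]-H^{\rm int}\big)+E-\sum_{k\in\mathcal S}\dot y_k\p_\zeta S_k,
\end{equation}
where $E=\sum E_k$ and $|\p_y^jH^{\rm int}|\lesssim\tau$. Moreover,
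\begin{gather}
\big|\p_y^j\big(J\Zt-(JZ_p)|_{p=\pt}\big)\big|\lesssim\rho+\tau,\label{alpha}\\
P\p_\zeta S_k=\p_yp^k+\p_yh^k,\qquad |h^k|+|\p_y^j\p_\zeta S_k|\lesssim\rho_k\quad(k\in\mathcal S),\label{shift-term}
\end{gather}
where $\p_\zeta S_k$ is evaluated at $(\zeta_k,y)$ before $\p_y$ is applied.
\end{Lem}

\begin{proof}
Since $\cD H[Z_{p_k}]=0$, equation \eqref{eq-ansatz} holds with
\[
H^{\rm int}=H[\Zt]-\sum_{k=1}^NH[Z^k]+\sum_{k=1}^{N-1}H[Z_{p_k}].
\]
Cut the half plane into $N$ sectors by the rays of speed $\frac12(\lambda_k(\pb)+\lambda_{k+1}(\pb))$. In the $k$-th sector and for $i\ne k$, let $p_i'$ be the end state of the $i$-th wave which faces that sector. The tails $Z^i-Z_{p_i'}$ and $p^i-p_i'$, with their derivatives, are $O(\delta_ie^{-c_0\delta_i(|y|+t)})$ there. Also $\Zt-Z^k=\sum_{i\ne k}(Z^i-Z_{p_i'})$ and
\[
H^{\rm int}=\big(H[\Zt]-H[Z^k]\big)-\sum_{i\ne k}\big(H[Z^i]-H[Z_{p_i'}]\big).
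\]
Each difference equals $H'+O(\e)$ applied to the jets of the corresponding tails. The terms with $H'$ cancel, which leaves $O(\tau)$. The same cancellation for the map $p\mapsto Z_p$, together with $Z^i=Z_{p^i}+O(\rho_i)$, gives \eqref{alpha}.

The equation of a shock gives $\sigma_kP\p_\zeta S_k=\p_yP\mathsf F[Z^k]$. By \eqref{S-est} and the Rankine--Hugoniot condition,
\[
P\mathsf F[Z^k]=F(p^k)+O(\rho_k)=\sigma_kp^k+\text{const}+O(\rho_k).
\]
As $\sigma_k$ is bounded away from $0$, this proves \eqref{shift-term}.
\end{proof}

\section{Shock profiles on $\Omega=\R\times\T$}\label{Sec-shock}

The proof is a long wave fixed point argument of the kind used in \cite{FP}.

\begin{proof}[Proof of Theorem \ref{Thm-shock}]
Write $\lambda,r,l$ for $\lambda_k,r_k,l_k$ at $p_l$. By \cite{Lax}, $p_r-p_l=-\delta r+O(\delta^2)$ and $\sigma=\lambda-\delta/2+O(\delta^2)$. We must solve $\sigma\p_\zeta S+\cN[S]=0$ on $\Omega$, where $\p_y$ is replaced by $\p=\p_\zeta+\p_y$ in $\cN$. Let $\Pi_0=P^TP\av\cdot$ and
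\[
\cK(S)=(I-\Pi_0)(\sigma\p_\zeta S+\cN[S])+P^T\big(\sigma(P\av S-p_l)-P\av{\mathsf F[S]}+F(p_l)\big).
\]
Then $(I-\Pi_0+\p_\zeta\Pi_0)\cK(S)=\sigma\p_\zeta S+\cN[S]$, so it suffices to solve $\cK(S)=0$. For constant $p$,
\begin{equation}\label{Gamma}
\cK(Z_p)=P^T\Gamma(p),\qquad\Gamma(p)=\sigma(p-p_l)-F(p)+F(p_l),
\end{equation}
and $\Gamma(p_l)=\Gamma(p_r)=0$. Let $\cX$ be the space with norm $\norm{\cosh(\delta\zeta/4b)U}_{H^{M+2}(\Omega)}$. Let $\cY$ be the space of those $U$ for which $\p_\zeta U$ and $\p^jU$, $j\le2d$, lie in $\cX$.

\textbf{Step 1. The linear operator.} Let $\cM$ be the linearization of $\cK$ at $Z_{p_l}$, with $\sigma$ replaced by $\lambda$. It is a Fourier multiplier in $\zeta$, and its symbol satisfies
\begin{equation}\label{M}
(I-\Pi_0+i\xi\Pi_0)\cM(\xi)=\cL_\xi(p_l)+i\lambda\xi .
\end{equation}
The operator $\cL_\xi$ is unitarily equivalent to $\cL_{\xi+2\pi}$, and its only spectrum on the imaginary axis is $0$. Since $\lambda\ne0$, sectoriality gives, for $p_l=\pb$ and real $|\xi|\ge\xi_0/2$, that the right side of \eqref{M} is invertible with
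\[
|\xi|\,\norm U+\sum_{j\le2d}\norm{(\p_y+i\xi)^jU}\lesssim\norm{(\cL_\xi(p_l)+i\lambda\xi)U}.
\]
By a Neumann series this persists for $p_l$ near $\pb$ and $\xi$ in a fixed strip around these half lines.

For $|\xi|\le\xi_0$ we use Lemma \ref{Lem-crit}, after decreasing $\xi_0$ if necessary. Since $\psi_j(0)=l_jP$, the functionals
\[
\tilde\psi_j(\xi)U:=(i\xi)^{-1}\av{\psi_j(\xi)(I-\Pi_0+i\xi\Pi_0)U}
\]
are analytic at $\xi=0$. By \eqref{M}, $\cM(\xi)^{-1}$ is the sum of an analytic term and of the terms $i\xi(\mu_j+i\lambda\xi)^{-1}\varphi_j\tilde\psi_j$. Only $j=k$ is singular. With $\varphi=\varphi_k(0)$ and $\tilde\psi=\tilde\psi_k(0)$, we get
\begin{equation}\label{Minv}
\cM(\xi)^{-1}=\frac{e^{-\xi^2}}{i\xi b}\,\varphi\,\tilde\psi+\mathcal R(\xi),
\end{equation}
where $\mathcal R$ is analytic and bounded in a fixed strip around $\R$.

Apply Plancherel's theorem on the lines $\operatorname{Im}\xi=\pm\delta/4b$. It shows that $\mathcal R:\cX\to\cY$ is bounded uniformly in $\delta$. For the higher derivatives, note that $\p_\zeta$ commutes with $\mathcal R$, and that $[\p,\cM]$ is bounded by derivatives $\p^j$ with $j\le2d$, so one can argue by induction.

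From \eqref{M} we have $\tilde\psi_k(\xi)\cM(\xi)=(i\xi b+O(\xi^2))\av{\psi_k(\xi)\,\cdot}$, and \eqref{Gamma} gives $\cM(0)\varphi=0$. Therefore
\begin{equation}\label{psi}
\tilde\psi P^T=l,\qquad\tilde\psi\cM(0)=0,\qquad\tilde\psi\cM(\xi)\varphi=i\xi b+O(\xi^2).
\end{equation}

\textbf{Step 2. Expansion at $Z_{p^\circ}$.} Write $\cK(Z_{p^\circ}+U)=\cK_0+\cM U+\mathcal BU+\mathcal Q(U)$, with $\mathcal B$ linear and $\mathcal Q$ of second order. Then $\norm{\mathcal B}_{\cY\to\cX}\lesssim\delta$. Since $H^{M+2}(\Omega)$ is an algebra, for small $U,U'$,
\[
\norm{\mathcal Q(U)-\mathcal Q(U')}_\cX\lesssim(\norm U_\cY+\norm{U'}_\cY)\norm{U-U'}_\cY .
\]
We have $\chi'=\delta\chi(1-\chi)/2b$. Expanding in the derivatives of $p^\circ$ gives
\[
\cK_0=P^T\Gamma(p^\circ)+i\delta\chi'\cM'(0)\varphi+O(\delta^3\chi(1-\chi)),
\]
also after differentiation. As a function of $\chi$, $\Gamma(p^\circ)$ vanishes at $0$ and $1$. Its second derivative is $O(\delta^2)$, and that of $l\,\Gamma(p^\circ)$ is $-\delta^2+O(\delta^3)$. By \eqref{psi}, the leading terms of $\tilde\psi\cK_0$ are $\frac12\delta^2\chi(1-\chi)-b\delta\chi'=0$. Hence
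\begin{equation}\label{K0}
\norm{\cK_0}_\cX\lesssim\delta^{3/2},\qquad\norm{\tilde\psi\cK_0}_\cX\lesssim\delta^{5/2}.
\end{equation}
Differentiating \eqref{Gamma} gives $D\cK(Z_p)\p_pZ_p\,r=P^T(\sigma-DF(p))r$. At $p=p^\circ$ we have $\p_pZ_p\,r-\varphi=O(\delta)$, and $\tilde\psi\cM(0)=0$. So at $p=p^\circ$,
\[
\tilde\psi D\cK(Z_p)\varphi=l(\sigma-DF(p^\circ))r+O(\delta^2)=\delta(\chi-\tfrac12)+O(\delta^2).
\]
Let $\mathcal G=e^{\p_\zeta^2}$. For $a=a(\zeta)$, the functions $\mathcal Ga-a$ and $\p_\zeta^j\mathcal Ga$, $j\ge1$, are bounded in $\cX$ by $\norm{a'}_\cX$. It follows that
\begin{equation}\label{B}
\norm{\tilde\psi\mathcal B(\varphi\mathcal Ga)-\delta(\chi-\tfrac12)a}_\cX\lesssim\delta^2\norm a_\cX+\delta\norm{a'}_\cX .
\end{equation}

\textbf{Step 3. The fixed point.} Put $U=\varphi\mathcal Ga+V$ and $\mathcal P=\cK_0+\mathcal BU+\mathcal Q(U)$. By \eqref{Minv}, we have $\cM U=-\mathcal P$ as soon as
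\begin{equation}\label{fix}
V=-\mathcal R\mathcal P,\qquad ba'+\delta(\chi-\tfrac12)a=-\big(\tilde\psi\mathcal P-\delta(\chi-\tfrac12)a\big).
\end{equation}
The homogeneous equation for $a$ is solved by $\chi'$. We solve with $a(0)=0$. The kernel $\chi'(\zeta)/b\chi'(\zeta')$ is $O(e^{-\delta|\zeta-\zeta'|/2b})$ for $\zeta'$ between $0$ and $\zeta$. By Young's inequality and the equation, $[a]:=\norm a_\cX+\delta^{-1}\norm{a'}_\cX$ is at most $C\delta^{-1}$ times the $\cX$ norm of the right side.

Let $(a_1,V_1)$ be the image of $(a,V)$ under the map defined by \eqref{fix}. By \eqref{K0} and \eqref{B},
\begin{align*}
[a_1]&\lesssim\delta^{3/2}+\delta[a]+\norm V_\cY+\delta^{-1}([a]+\norm V_\cY)^2,\\
\norm{V_1}_\cY&\lesssim\delta^{3/2}+\delta([a]+\norm V_\cY)+([a]+\norm V_\cY)^2,
\end{align*}
and the corresponding Lipschitz bounds hold. Fix a large $C_1$ and use the norm $[a]+C_1\norm V_\cY$. For small $\delta$, the map is a contraction on a ball of radius $C\delta^{3/2}$. It preserves real functions. Sobolev's inequality now gives \eqref{S-est}.
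\end{proof}

\section{Averaging inequality on $\Omega=\R\times\T$}\label{Sec-av}

Let $0<\kappa\le\xi_0$. For a smooth matrix $\Psi(\xi,y)$, periodic in $y$, define $\cT_\Psi$ by
\[
\widehat{\cT_\Psi z}(\xi)=\mathbf 1_{|\xi|\le\kappa}\int_\R e^{-i\xi y}\Psi(\xi,y)z(y)\,dy .
\]
Expanding $\Psi$ in a Fourier series in $y$ and using the Cauchy--Schwarz inequality shows that $\norm{\cT_\Psi z}\lesssim\norm z$, uniformly in $\kappa$.

\begin{Lem}[Averaging inequality]\label{Lem-av}
Let $G(\zeta,y)$ belong to $H^1(\R;L^2(\T))$ and let $G^\Delta(y)=G(y,y)$. Then
\[
\norm{\cT_\Psi G^\Delta-\av{\Psi(0,\cdot)G}}_{L^2(\R)}\le C_\kappa\norm{\p_\zeta G}_{L^2(\Omega)}.
\]
If $\Psi(0,y)\equiv P$, then for every $z\in L^2(\R)$ we can write $\cT_\Psi z=Pz+\p_yh$ with $\norm h\le C_\kappa\norm z$.
\end{Lem}

\begin{proof}
By density we may take $G$ smooth and compactly supported. Let $\hat G$ be its Fourier transform in $\zeta$. For $|\xi|\le\kappa$,
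\[
\widehat{\cT_\Psi G^\Delta}(\xi)=\sum_{j\in\mathbb Z}\av{e^{-2\pi ijy}\,\Psi(\xi,y)\,\hat G(\xi-2\pi j,y)}.
\]
For $j\ne0$ we have $|\hat G(\xi-2\pi j,y)|\lesssim|j|^{-1}|\widehat{\p_\zeta G}(\xi-2\pi j,y)|$. The intervals $[-\kappa,\kappa]-2\pi j$ are disjoint, so these terms contribute at most $C\norm{\p_\zeta G}$. The term $j=0$ differs from $\av{\Psi(0,\cdot)\hat G(\xi,\cdot)}$ by $O(|\xi|\norm{\hat G(\xi,\cdot)})$. On $|\xi|>\kappa$ use $1\le|\xi|/\kappa$. This proves the inequality.

For the last claim, $(\Psi-P)/i\xi$ is a smooth symbol on $|\xi|\le\kappa$, and we take $\hat h=-P\hat z/i\xi$ on $|\xi|>\kappa$.
\end{proof}

From now on $\Psi=\sum_jr_j\psi_j(\xi)$, evaluated at $p=\pb$, and $\cT=\cT_\Psi$. Then $\Psi(0,y)=P$, and $\cT$ preserves real functions. Moreover
\begin{equation}\label{TL}
\cT\cL=\mu(-i\p_y)\cT,\qquad\mu(\xi)=\sum_j\mu_j(\xi)r_jl_j=-i\xi A-\xi^2B+O(\xi^3),
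\end{equation}
where $A=DF(\pb)$ and $B=\sum_jb_jr_jl_j$ at $\pb$. Integration by parts gives $\cT\cD=-\p_y\cT_1$, where $\cT_1=\cT_{\Psi_1}$ and, for $Ph_2=0$,
\[
\Psi_1(h_1,h_2)=\Psi h_1-(i\xi)^{-1}\big((\p_y\Psi)h_1+\Psi h_2\big).
\]
This symbol is smooth because $\Psi(0,y)=P$. Put $\hat H(y,\ba)=H(y,\ba)-H'(y)\ba$. We claim that
\begin{equation}\label{flux}
\av{\Psi_1(0,\cdot)\hat H(\cdot,JZ_p)}=F(p)-Ap .
\end{equation}
Indeed, for periodic $h$ we have $\av{\Psi_1h}=\av{\Psi h_1}-(i\xi)^{-1}\av{\Psi\cD h}$. Taking $h=H[Z_p]$ gives $F(p)$ at $\xi=0$. For periodic $U$ and $J_\xi=e^{-i\xi y}Je^{i\xi y}$,
\[
-i\xi\av{\Psi_1H'J_\xi U}=\av{\Psi\cL_\xi U}=\mu(\xi)\av{\Psi U}.
\]
Dividing by $-i\xi$ and letting $\xi\to0$ gives $\av{\Psi_1(0,\cdot)H'JU}=AP\av U$. With $U=Z_p$ this proves \eqref{flux}.

\begin{Lem}\label{Lem-damp}
If $\p_tq=\cL q+\mathsf f$ on $[0,T]$, then, with $C_\kappa$ independent of $T$,
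\[
\sup_t\norm q_{H^s}^2+\int_0^T\big(\norm q_{H^{s+d}}^2+\norm{q_t}_{H^{s-d}}^2\big)\le C_\kappa\Big(\norm{q(0)}_{H^s}^2+\int_0^T\big(\norm{\mathsf f}_{H^{s-d}}^2+\norm{\cT q}^2\big)\Big).
\]
\end{Lem}

\begin{proof}
Let $\Pi$ be the Bloch projection onto the modes $\varphi_j(\xi)$, $|\xi|\le\kappa$. It commutes with $\cL$, and $\norm{\Pi q}\lesssim\norm{\cT q}$. The rest of the spectrum lies in $\{\operatorname{Re}\mu\le-c_0\kappa^2\}$. By sectoriality and compactness in $\xi$, the semigroup $e^{t\cL}(I-\Pi)$ decays exponentially on $L^2$. Duhamel's formula then bounds $\int_0^T\norm q^2$ by the right side. G\aa rding's inequality gives an energy $\mathcal E\simeq\norm q_{H^s}^2$ with $\mathcal E'+c_0\norm q^2_{H^{s+d}}\lesssim\norm q^2+\norm{\mathsf f}_{H^{s-d}}^2$, which completes the proof.
\end{proof}

\section{A priori estimates and proof}\label{Sec-apriori}

Define the perturbation, its critical part and the remainder by
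\[
z=Z-\Zt,\qquad w=\cT z,\qquad q=z-Y,\qquad Y=Z_{\pt+w}(y)-Z_{\pt}(y).
\]
Since $\hat w$ is supported in $[-\kappa,\kappa]$, we have $\norm{\p_y^jw}\le\kappa^{j-1}\norm{w_y}$ for $j\ge1$. Put $v_j=l_j(\pt)w$ and choose the shifts by
\begin{equation}\label{shift}
\dot y_k=\frac1{\delta_k}\int_\R|\nu_k|v_k\,dy,\qquad y_k(0)=0,\qquad k\in\mathcal S .
\end{equation}
As $\int|\nu_k|\,dy=\delta_k$, we have $|\dot y_k|\lesssim\norm w_{L^\infty}$. With $|\nu|=\sum|\nu_k|$, the dissipation is
\[
D=\norm{w_y}^2+\int_\R|\nu||w|^2dy+\sum_k\delta_k\dot y_k^2 .
\]
We shall use
\begin{equation}\label{weight}
\norm{\rho w}^2+\sum_k\dot y_k^2\norm{\rho_k}^2\lesssim\e D .
\end{equation}
For a rarefaction wave this follows from $\nu_k\lesssim\e$. For a shock, $\norm{\rho_k}^2\lesssim\delta_k^2$. Averaging $|w(y)|^2\le2|w(y')|^2+2|y-y'|\norm{w_y}^2$ against $|\nu_k(y')|/\delta_k$ gives $|w(y)|^2\lesssim(|\zeta_k|+\delta_k^{-1})D$, and we integrate this against $\rho_k^2$.

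\begin{Thm}[A priori estimates]\label{Thm-apriori}
There are $\kappa,\eta_0,C>0$ with the following property. Suppose that \eqref{eqZ}, \eqref{data} and \eqref{shift} hold on $[0,T]$, that $z\in C([0,T];H^s)\cap L^2(0,T;H^{s+d})$, and that
\[
\eta:=\e^{1/2}+\sup_{[0,T]}\norm z_{H^s}\le\eta_0 .
\]
Then
\begin{equation}\label{apriori}
\sup_{[0,T]}\norm z_{H^s}^2+\int_0^T\big(D+\norm{w_t}^2+\norm q_{H^{s+d}}^2+\norm{q_t}^2_{H^{s-d}}\big)dt\le C\e^{1/6}.
\end{equation}
\end{Thm}

\begin{proof}
Constants may depend on $\kappa$ in Steps 1 and 2, where they are written $C_\kappa$. They do not depend on $\kappa$ in Steps 3 and 4. Set
\[
\Sigma=\eta\big(D^{1/2}+\norm q_{H^{s+d}}\big)+\mathsf n^{1/2}.
\]

\textbf{Step 1. The equation for $w$.} Let $\ba_0$ and $\ba_1$ be the values of $(JZ_p)(y)$ at $p=\pt$ and $p=\pt+w$. Let $\alpha=J\Zt-\ba_0$ and $\beta=Jz-(\ba_1-\ba_0)$, so that $JZ=\ba_1+\alpha+\beta$. By \eqref{eq-ansatz},
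\begin{equation}\label{eqz}
\p_tz=\cL z+\cD(G+R+H^{\rm int})+\sum_{k\in\mathcal S}\dot y_k\p_\zeta S_k-E,
\end{equation}
where $G=\hat H(\ba_1)-\hat H(\ba_0)$ and
\[
R=\big[\hat H(\ba_1+\alpha+\beta)-\hat H(\ba_1+\alpha)\big]+\big[\hat H(\ba_1+\alpha)-\hat H(\ba_1)-\hat H(\ba_0+\alpha)+\hat H(\ba_0)\big].
\]
Every term of $\beta-Jq=JY-(\ba_1-\ba_0)$ contains either a derivative of $w$ or a factor $O(\rho|w|)$. Hence
\[
\norm{JY-(\ba_1-\ba_0)}_{H^{s}}\le C_\kappa D^{1/2},\qquad\norm\beta_{H^{s-d+1}}\le C_\kappa(\norm q_{H^{s+d}}+D^{1/2}),\qquad\norm\beta_{L^\infty}\le C_\kappa\eta .
\]
The derivative of $\hat H$ vanishes at $JZ_{\pb}$, and $\ba_1+\alpha-JZ_{\pb}$ is $O(\eta)$ in $W^{s,\infty}$. By Moser's inequality, the first bracket in $R$ is at most $C_\kappa\eta\norm\beta_{H^{s-d+1}}$ in $H^{s-d+1}$. The second bracket is bilinear in $\alpha$ and $w$ with smooth bounded coefficients. By \eqref{alpha}, its norm is at most $C_\kappa(\norm{\rho w}+\norm\tau+\e\norm{w_y})$. With \eqref{weight} and Lemmas \ref{Lem-rare} and \ref{Lem-ansatz}, we obtain
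\begin{equation}\label{errors}
\norm R_{H^{s-d+1}}+\norm{H^{\rm int}}_{H^s}+\norm E_{H^s}+\sum_k|\dot y_k|\big(\norm{\p_\zeta S_k}_{H^s}+\norm{h^k}\big)\le C_\kappa\Sigma .
\end{equation}

The function $G$ is the diagonal trace of a function on $\Omega$, obtained by evaluating $\pt$ and $w$ at $\zeta$. That function satisfies $|\p_\zeta G|\lesssim\eta|w_\zeta|+\rho|w|$. Lemma \ref{Lem-av} and \eqref{flux} give
\[
\norm{\cT_1G-(F(\pt+w)-F(\pt)-Aw)}\le C_\kappa\Sigma .
\]
Now apply $\cT$ to \eqref{eqz}. Use \eqref{TL}, \eqref{shift-term}, and the last claim of Lemma \ref{Lem-av} for $\p_\zeta S_k$ and $E$. We arrive at
\begin{gather}
\p_tw+\p_y\big(F(\pt+w)-F(\pt)\big)=Bw_{yy}+\p_yh+\sum_k\dot y_k\p_yp^k-PE,\label{eqw}\\
\norm h\le C\kappa D^{1/2}+C_\kappa\Sigma .\label{h}
\end{gather}
The first term in \eqref{h} comes from the $O(\xi^3)$ in \eqref{TL}, and its constant $C$ does not depend on $\kappa$. Restricting \eqref{eqw} to the frequencies $|\xi|\le\kappa$ gives
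\begin{equation}\label{wt}
\norm{w_t}_{H^s}\le C_\kappa(D^{1/2}+\Sigma).
\end{equation}

\textbf{Step 2. The remainder.} By \eqref{eqz}, $\p_tq=\cL q+\mathsf f$ with
\[
\mathsf f=\cD\big(H'(JY-\ba_1+\ba_0)+H(\ba_1)-H(\ba_0)+R+H^{\rm int}\big)+\sum_k\dot y_k\p_\zeta S_k-E-\p_tY .
\]
For constant $p$ we have $\cD H[Z_p]=0$. So $\cD(H(\ba_1)-H(\ba_0))$ is $O(|w_y|+\rho|w|)$, with a similar bound for its derivatives. Also $\p_tY=O(|w_t|+\rho|w|)$. By \eqref{errors} and \eqref{wt}, $\norm{\mathsf f}_{H^{s-d}}\le C_\kappa(D^{1/2}+\Sigma)$.

Since $P\av{Z_p}=p$, Lemma \ref{Lem-av} gives $\norm{\cT q}=\norm{w-\cT Y}\le C_\kappa D^{1/2}$. By \eqref{data} and \eqref{ansatz}, $\norm{z(0)}_{H^s}\lesssim\e^{1/2}$. For small $\eta$, Lemma \ref{Lem-damp} and \eqref{n} now yield
\begin{equation}\label{q}
\sup_t\norm q_{H^s}^2+\int_0^T\big(\norm q_{H^{s+d}}^2+\norm{q_t}_{H^{s-d}}^2\big)\le C_\kappa\Big(\e^{1/6}+\int_0^TD\Big).
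\end{equation}

\textbf{Step 3. The energy estimate.} Here $\lambda_j,l_j,r_j$ are evaluated at $\pt$, and $b_j=b_j(\pb)$. By construction,
\[
\p_yp^k=\nu_k\tilde r_k,\qquad\p_tp^k=-\varsigma_k\nu_k\tilde r_k,\qquad\p_t|\nu_k|+\p_y(\varsigma_k|\nu_k|)=0,
\]
where $\tilde r_k=r_k+O(\e)$ and $\varsigma_k=\lambda_k+O(\eta)$. Let $Q_j(\pt,v)=l_j(F(\pt+w)-F(\pt)-DF(\pt)w)$. We multiply \eqref{eqw} by $l_j$. The derivatives of $l_j$ produce the term
\[
\sum_k\nu_k(Dl_j\,\tilde r_k)(DF(\pt)-\varsigma_k)w,
\]
and in its $k$-th summand the coefficient of $v_k$ is $O(\eta|\nu_k|)$. Hence
\begin{equation}\label{eqv}
\p_tv_j+\p_y\big(\lambda_jv_j+Q_j-b_j\p_yv_j-h_j\big)=\dot y_j\nu_j+\mathsf g_j,
\end{equation}
where $|h_j|\lesssim|h|+\e|w_y|+|\nu||v|$ and
\[
|\mathsf g_j|\lesssim\sum_{i\ne k}|\nu_k||v_i|+|\nu|\big(\eta|v|+|w_y|+|h|\big)+\e\sum_k|\dot y_k\nu_k|+\omega .
\]
Introduce the transversal quantities
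\[
\mathsf I=\sum_{i\ne k}v_i^2v_k^2,\qquad I=\int_\R\Big(\mathsf I+\sum_{i\ne k}|\nu_k|v_i^2\Big)dy .
\]
Let $Q_{ji}(\pt,v_i)$ be the restriction of $Q_j$ to the $i$-th coordinate axis. Then $Q_{ji}=O(v_i^2)$ and $Q_j=\sum_iQ_{ji}+O(\mathsf I^{1/2})$. Consequently
\[
Q_j\p_yv_j=\p_y\Big(\int_0^{v_j}Q_{jj}(\pt,a)\,da+\sum_{i\ne j}v_jQ_{ji}\Big)+O\big(\mathsf I^{1/2}|v_y|+|\nu||v|^3\big).
\]
Also $\p_y\lambda_j=\nu_j+O(\e|\nu_j|+\sum_{k\ne j}|\nu_k|)$. Multiply \eqref{eqv} by $v_j$ and put $e_j=v_j^2/2$. We get
\begin{equation}\label{local}
\p_te_j+\p_y(\lambda_je_j+\Phi_j)=-\mathsf d_j+\mathsf s_j,\qquad\mathsf d_j=b_j(\p_yv_j)^2+\nu_je_j-\dot y_j\nu_jv_j,
\end{equation}
with
\begin{align}
|\Phi_j|&\lesssim|v_j|\big(v_j^2+\mathsf I^{1/2}+|w_y|+|h|+|\nu||v|\big),\label{Phi}\\
\norm{\mathsf s_j}_{L^1}&\lesssim\eta D+D^{1/2}\big(I^{1/2}+\norm h\big)+D^{1/4}\norm\omega_{L^1}.\label{sj}
\end{align}
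In \eqref{sj} we used the Cauchy--Schwarz inequality and the bounds $|\nu|\lesssim\eta^2$, $\norm v_{L^\infty}\lesssim\min(\eta,D^{1/4})$ and $\norm{\dot y_k\nu_kv}_{L^1}\lesssim D$.

For a rarefaction wave, $\nu_j\ge0$ and $\dot y_j=0$. For a shock we use the inequality
\[
\int_0^1|v-\bar v|^2d\chi\le\frac12\int_0^1\chi(1-\chi)|\p_\chi v|^2d\chi,\qquad \bar v=\int_0^1v\,d\chi,
\]
of \cite{KV}, which follows by expanding in Legendre polynomials. Take $\chi=\chi_j(\zeta_j)$, so that $|\nu_j|\,dy=\delta_j\,d\chi$ and $\bar v_j=\dot y_j$. The inequality becomes
\[
\int_\R|\nu_j|v_j^2\,dy\le b_j(p_{j-1})\norm{\p_yv_j}^2+\delta_j\dot y_j^2 .
\]
Since $b_j(p_{j-1})=b_j+O(\e)$, it follows that $\int\mathsf d_j\,dy\ge\frac13b_j\norm{\p_yv_j}^2+\frac12\delta_j\dot y_j^2$. Summing over all waves gives $D\lesssim\sum_j\int\mathsf d_j\,dy+I$. Now \eqref{local}, \eqref{sj} and Young's inequality yield
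\begin{equation}\label{energy}
\frac d{dt}\sum_j\int_\R e_j\,dy+c_0D\lesssim I+\norm h^2+\mathsf n .
\end{equation}

\textbf{Step 4. The interaction estimate.} Put $W=D+I+\norm h^2+\mathsf n$, so that $\norm{\mathsf s_j-\mathsf d_j}_{L^1}\lesssim W$. For $i<j$ let
\[
\Xi_i(y,t)=\int_y^\infty(e_i+|\nu_i|)\,dy'=O(\eta^2).
\]
By \eqref{local} and the conservation law for $|\nu_i|$,
\begin{align*}
\frac d{dt}\int_\R\Xi_ie_j\,dy={}&-\int_\R\big((\lambda_j-\lambda_i)e_i+(\lambda_j-\varsigma_i)|\nu_i|\big)e_j\,dy\\
&+\int_\R\big(\Phi_ie_j-(e_i+|\nu_i|)\Phi_j\big)dy+O(\eta^2W).
\end{align*}
By \eqref{Phi}, since $|v_iv_j|\le\mathsf I^{1/2}$,
\[
|\Phi_i|e_j+e_i|\Phi_j|\lesssim\eta\,\mathsf I^{1/2}\big(\mathsf I^{1/2}+|w_y|+|h|+|\nu||v|\big),
\]
and $|\nu_i\Phi_j|\lesssim|\nu||v|(|v|^2+|w_y|+|h|+|\nu||v|)$. So the second integral is $O(\eta W)$. For $i>j$ use $\Xi_i=\int_{-\infty}^y(e_i+|\nu_i|)\,dy'$, which reverses the signs of both integrals. We sum over $i\ne j$ and integrate in time. Strict hyperbolicity gives
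\[
\int_0^TI\lesssim\eta^2\sup_t\norm w^2+\eta\int_0^TW .
\]
Together with \eqref{energy} and \eqref{n}, this gives for small $\eta$
\begin{equation}\label{macro}
\sup_t\norm w^2+\int_0^TD\le C\Big(\e^{1/6}+\int_0^T\norm h^2\Big),
\end{equation}
with $C$ independent of $\kappa$.

\textbf{Step 5. Conclusion.} By \eqref{h} and \eqref{q},
\[
\int_0^T\norm h^2\le(C\kappa^2+C_\kappa\eta^2)\int_0^TD+C_\kappa\e^{1/6}.
\]
We fix first $\kappa$ and then $\eta_0$ so small that the first term is absorbed in \eqref{macro}. Then \eqref{macro}, \eqref{q}, \eqref{wt} and $\norm z_{H^s}\lesssim\norm q_{H^s}+\norm w$ give \eqref{apriori}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm}]
Suppose that the solution has been constructed up to a time $t_0\ge0$, with $\eta$ small. Freeze the shifts at their values at $t_0$. The difference between $Z$ and this frozen ansatz solves
\[
\p_tz=\cL z+\cD\big(\hat H(J\Zt+Jz)-\hat H(J\Zt)+H^{\rm int}\big)-E .
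\]
On the ball of radius $C\eta$ in $C([t_0,t_0+1];H^s)\cap L^2(t_0,t_0+1;H^{s+d})$, Moser's inequality shows that the term containing $\hat H$ is Lipschitz with values in $L^2H^{s-d}$, with constant $O(\eta)$. The source terms are $O(\e^{1/8})$ in that space. The parabolic energy estimate and the contraction principle therefore extend $Z$ to $[t_0,t_0+1]$.

The right side of \eqref{shift} is continuous in $t$ and locally Lipschitz in the shifts, so the shifts extend as well. By Theorem \ref{Thm-apriori} and continuity, for small $\e_0$ the solution is global and \eqref{apriori} holds with $T=\infty$. In particular $\norm{Z-Z_{\pb}}_{L^\infty}\lesssim\e^{1/12}$, so $\ell\ge\frac12$. We recover $X$ from \eqref{gauge} and $X(\cdot,0)=X_0$. Since $s\ge2d+1$, the function $u=\mathsf u\circ X^{-1}$ is a classical solution of \eqref{eq}.

By \eqref{apriori}, the functions $\norm{w_y}^2$ and $\norm q_{H^s}^2$ are integrable on $(0,\infty)$, and so are their time derivatives. Hence both tend to zero. Since $\norm w_{L^\infty}^2\le2\norm w\norm{w_y}$, we obtain
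\[
\norm{z(t)}_{W^{s-1,\infty}}+\sum_k|\dot y_k(t)|\to0 .
\]
For each rarefaction wave, $\nu_k$ and $p^k-p_k^R(y/t)$ tend to zero uniformly. So $\norm{\Zt-Z^R}_{L^\infty}\to0$, and \eqref{conv} follows.

Finally, the functions $X^a(y,t)=a^{-1}X(ay,at)$ are uniformly Lipschitz, and $X^a(0,0)\to0$ as $a\to\infty$. Outside any conical neighborhood of the shock rays, $JZ-(JZ_p)|_{p=p^R(y/t)}$ tends to zero uniformly as $t\to\infty$. Hence $\p_tX^a\to c(p^R(y/t))$ almost everywhere. By periodicity in the fast variable, $\p_yX^a\to\Lambda(p^R(y/t))$ weakly. So $X^a$ converges locally uniformly to a Lipschitz function which is homogeneous of degree one and has these derivatives. Euler's identity at $t=1$ gives the last assertion.
\end{proof}

\end{document}
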